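\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}

\newcommand{\C}{\mathcal{C}_1^n}
\newcommand{\T}{\mathcal{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ty}{\mathbf{t}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Scaling limit for the mixing time of the random walk on the giant component of the supercritical random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the simple random walk on the giant component of $G(n,c/n)$, $c>1$, the mixing time from the worst starting point, divided by $\log^2 n$, is shown to converge in probability. The limit is expressed in terms of Brownian motions on measured real trees. The relaxation time is shown to be asymptotic to $8\kappa^{-2}\log^2n$, where $\kappa$ is the area of an explicit planar region. The same area gives the exact constant in the Lifshitz tail of the graph Laplacian for every $c\neq1$.
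\end{abstract}

\section{Introduction}

The order of the mixing time of the simple random walk on the largest component $\C$ of the Erd\H{o}s-R\'enyi graph $G(n,c/n)$ is known from the critical point upwards. In the critical window it is $n$ (\cite{NP}). For $c=1+\eps$ with $\eps\to0$ and $\eps^3n\to\infty$, it is $\eps^{-3}\log^2(\eps^3n)$ (\cite{DLPmix}). For fixed $c>1$ it is $\log^2n$, by theorems of Fountoulakis and Reed \cite{FR} and of Benjamini, Kozma and Wormald \cite{BKW}. In the critical window there is also a limit theorem (\cite{CHK}), which builds on Croydon's scaling limit for the walk \cite{Cro}. For fixed $c>1$, the walk from a typical vertex has cutoff at a constant multiple of $\log n$ (\cite{BLPS}). The mixing time, however, is determined by the worst vertex, and to our knowledge it has remained open whether its ratio to $\log^2n$ converges. Our aim is to prove that it does, and to identify the limit.

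Let $X$ be the simple random walk on $\C$ in continuous time, with unit jump rate and stationary law $\pi$. Set
\[d_n(t):=\max_{x\in\C}\left\|\PP_x(X_t\in\cdot)-\pi\right\|_{TV},\qquad t_{\rm mix}(\eps):=\inf\{t:d_n(t)\leq\eps\}.\]
The slow starting points lie in trees with of order $\log n$ vertices that hang off the rest of the graph. We describe their scaling limits by \emph{traps}. A trap $\T$ is a finite tree with a root of degree one, in which each edge $e$ is a segment of length $\ell_e>0$ carrying a uniformly spread mass $m_e\geq\ell_e$. Its \emph{cost} is
\begin{equation}\label{cost}
I(\T):=\sum_eI(\ell_e,m_e),\qquad I(\ell,m):=(c-1-\log c)m+\ell+(m-\ell)\log\left(1-\frac{\ell}{m}\right),
\end{equation}
where $0\log0:=0$. A trap carries a natural Brownian motion, and we write $\tau$ for the time at which this hits the root. With
\begin{equation}\label{phi}
\Phi(t):=\sup\left\{\PP^\T_x(\tau>t):\ I(\T)\leq1,\ x\in\T\right\},
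\end{equation}
our main result is that, in probability,
\begin{equation}\label{main}
d_n(t\log^2n)\rightarrow\Phi(t),\qquad \frac{t_{\rm mix}(\eps)}{\log^2n}\rightarrow\Phi^{-1}(\eps),
\end{equation}
for every $t>0$ and $\eps\in(0,1)$. The precise statement is Theorem \ref{mix}.

The method comes from \cite{Cro}. There, a component of the critical graph is treated as an electrical network obtained by fusing points of a tree. The walk is approximated by projecting the mass onto a subtree with boundedly many leaves, and the approximating process depends continuously on the lengths and masses. We apply this scheme to small sets with few boundary edges, after fusing everything outside the set into a single root. Here the projection has a second use. It leaves only polylogarithmically many possible outcomes, and the expected number of sets with each outcome can be computed, which is how (\ref{cost}) arises. We must also show that the walk mixes quickly once it has left a suitable set of this kind. For this we combine the exit frequencies of \cite{LW}, their application to connected sets in \cite{FRb}, and a smoothing argument in the spirit of \cite{PS}.

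For the relaxation time $t_{\rm rel}$, the inverse of the spectral gap of $X$, the corresponding variational problem can be solved. Let
\begin{equation}\label{kappa}
\kappa=\kappa(c):={\rm Area}\left\{(x,y)\in\mathbb{R}^2:\ x^2+y^2+e^{-y^2}\leq c-\log c\right\}.
\end{equation}
We show in Theorem \ref{rel} that, in probability,
\begin{equation}\label{relres}
\frac{t_{\rm rel}}{\log^2n}\rightarrow\frac{8}{\kappa^2}.
\end{equation}
When the mean degree is of order $\log n$, the gap of the graph Laplacian is governed by bare pendant paths (\cite{DR}). This is not so for fixed $c$, where the optimal traps grow heavier towards their tips. At $c=2$, for example, the limit in (\ref{relres}) is about $2.4$, whereas bare paths give about $0.47$.

Finally, the same trees determine the density of small eigenvalues. Let $N(E)$ be the limiting proportion of eigenvalues of the Laplacian of $G(n,c/n)$ that lie in $(0,E]$. Bray and Rodgers \cite{BR} argued non-rigorously that $-\log N(E)$ is of order $E^{-1/2}$ as $E\downarrow0$. This exponent was proved for $c<1$ in \cite{KKM}, with different constants in the upper and lower bounds; for $c>1$, see \cite{HMT}. In Theorem \ref{lif} we obtain
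\begin{equation}\label{lifres}
\lim_{E\downarrow0}\sqrt{E}\log N(E)=\begin{cases}-\kappa,&c<1,\\-\kappa/2,&c>1.\end{cases}
\end{equation}
All our results are for fixed $c$, and we do not have a closed form for $\Phi$.

Section \ref{sectrap} introduces the limiting processes and solves the variational problem behind (\ref{relres}). Section \ref{secstab} contains the continuity result that we need. Sets with small boundary are studied in Section \ref{secthin}, and are approximated by traps and counted in Section \ref{secskel}. We prove (\ref{main}) in Section \ref{secmix}, and (\ref{relres}) and (\ref{lifres}) in Section \ref{secspec}. Three lemmas about general graphs are kept for the appendix.

\section{Brownian motion on traps}\label{sectrap}

In this section, which is deterministic, we define the processes appearing in (\ref{phi}) and establish the properties of $\Phi$. Throughout the article, $c\in(0,\infty)\backslash\{1\}$ is fixed, $\alpha:=c-1-\log c>0$, and $\mu\in(0,1)$ solves $\mu e^{-\mu}=ce^{-c}$. Constants $C$ depend only on $c$.

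Let $T$ be a finite tree whose edges are line segments, with a root $\rho$ of degree one. Let $g(x,y)$ be the length of the common part of the paths from $\rho$ to $x$ and to $y$. We allow two kinds of speed measure $\nu$. Either $\nu$ has a constant positive density on each edge, and the state space is $S=T\backslash\{\rho\}$; or $\nu$ consists of a positive atom at each non-root vertex, and $S$ is the set of these vertices. The resistance form $\En(f)=\int_T(f')^2$ determines a $\nu$-symmetric Markov process, which we kill at the hitting time $\tau$ of $\rho$. In the atomic case, it jumps from $x$ along an edge of length $\ell$ at rate $1/(\ell\nu(\{x\}))$. We call $(T,\nu)$ a \emph{killed tree}, and say that it is \emph{$M$-bounded} if $g\leq M$ and $\nu(S)\leq M$.

The killed process has Green kernel $g$ and a continuous transition density (see \cite{Kig1,Kig2}). So the operator $Gf(x):=\int g(x,y)f(y)\nu(dy)$ has an orthonormal basis of continuous eigenfunctions $\psi_j$ with eigenvalues $1/\lambda_j$, and
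\[g(x,x)=\sum_j\frac{\psi_j(x)^2}{\lambda_j},\qquad F_x(t):=\PP_x(\tau>t)=\sum_je^{-\lambda_jt}\psi_j(x)\langle\psi_j,1\rangle.\]
The smallest of the $\lambda_j$ is $\lambda(T)=\min\{\En(f)/\int f^2d\nu:f(\rho)=0,\ f\not\equiv0\}$.

A trap is regarded as a killed tree by taking $\nu=2m$, where $m$ is its mass measure. The factor $2$ is the asymptotic mean degree of a tree. We write $aT$ for $T$ with its lengths and measure multiplied by $a$. This multiplies $\tau$ by $a^2$, $\lambda$ by $a^{-2}$, and the cost of a trap by $a$. Since $I(\ell,m)\geq\alpha m$, traps of cost at most one are $(2/\alpha)$-bounded.

\begin{lem}\label{reg} For an $M$-bounded killed tree, $F_x$ extends holomorphically to $\{\Re z>0\}$, and
\[|F_x(z)|\leq M(\Re z)^{-1/2},\qquad|F_x'(t)|\leq Mt^{-3/2}.\]
Moreover, $e^{-\lambda(T)t}\leq\sup_xF_x(t)\leq Me^{-\lambda(T)(t-1)}$ for $t\geq1$.
\end{lem}
\begin{proof} We have $F_x(t)=\sum_ja_j\lambda_j^{1/2}e^{-\lambda_jt}$, where $\sum_j|a_j|\leq(g(x,x)\nu(S))^{1/2}\leq M$ by Cauchy-Schwarz. All the upper bounds follow, because $u^{1/2}e^{-u}$ and $u^{3/2}e^{-u}$ are at most one. For the lower bound, let $\psi$ be a principal eigenfunction with $\max|\psi|=\psi(x)=1$. Then $e^{-\lambda(T)t}=\EE_x(\psi(X_t);\tau>t)\leq F_x(t)$.
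\end{proof}

We next find the best trade-off between cost and principal eigenvalue. The lower bound uses the Modica-Mortola inequality from the theory of phase transitions (see \cite{Mod}).

\begin{propn}\label{var} The infimum of $I(\T)^2\lambda(\T)$ over all traps is $\kappa^2/8$.
\end{propn}
\begin{proof} For $\theta\in[0,\alpha]$, let $V(\theta)$ be the solution $v\geq0$ of $v-1+e^{-v}=\alpha-\theta$. Then $V(\alpha)=0$, $V'=-1/(1-e^{-V})$ on $[0,\alpha)$, and (\ref{kappa}) reads
\[\kappa=4\int_0^{\sqrt\alpha}\sqrt{V(x^2)}\,dx.\]
For $\varrho\geq1$, put $y=1-1/\varrho$ and $v=V(\theta)$. Direct substitution gives
\begin{equation}\label{dual}
I(1,\varrho)-\theta\varrho-V(\theta)=\varrho\left(e^{-v}-y+y\log(ye^{v})\right)\geq0,
\end{equation}
with equality when $\varrho=1/(1-e^{-v})$.

Let $\T$ be a trap with mass density $\varrho$, so that $I(\T)=\int_\T I(1,\varrho)$. Let $f$ be a principal eigenfunction, scaled so that $\max f^2=\alpha$, and put $s=1/(2\lambda(\T))$. Then $\int f^2\varrho=s\int(f')^2$. Applying (\ref{dual}) pointwise with $\theta=f^2$,
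\[I(\T)\geq\int_\T\left(V(f^2)+s(f')^2\right)\geq2\sqrt{s}\int_\T\sqrt{V(f^2)}\,|f'|\geq\frac{\kappa\sqrt s}{2}.\]
The last step holds because $|f|$ runs from $0$ to $\sqrt\alpha$ along some path. Hence $I(\T)^2\lambda(\T)\geq\kappa^2/8$.

Conversely, fix $0<a<\sqrt\alpha$. Solve $f'=\sqrt{V(f^2)}$, $f(0)=0$, up to the point $\ell$ at which $f(\ell)=a$. Equip $[0,\ell]$ with the continuous density $\varrho=1/(1-e^{-V(f^2)})>1$. Then $f''=-\varrho f$, and so
\[\int_0^\ell(f')^2=\int_0^a\sqrt{V(x^2)}\,dx=:J_a,\qquad\int_0^\ell f^2\varrho=J_a-a\sqrt{V(a^2)}.\]
By the equality case of (\ref{dual}), $\int_0^\ell I(1,\varrho)=\int_0^\ell(V(f^2)+f^2\varrho)\leq2J_a\leq\kappa/2$. The Rayleigh quotient $\int(f')^2/(2\int f^2\varrho)$ tends to $1/2$ as $a\uparrow\sqrt\alpha$. Approximating $\varrho$ uniformly by step functions gives traps with $I^2\lambda$ arbitrarily close to $\kappa^2/8$.
\end{proof}

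\begin{propn}\label{profile} The function $\Phi$ is a continuous, strictly decreasing bijection from $(0,\infty)$ to $(0,1)$. For $t\geq1$,
\begin{equation}\label{tail}
e^{-\kappa^2t/8}\leq\Phi(t)\leq2\alpha^{-1}e^{-\kappa^2(t-1)/8}.
\end{equation}
\end{propn}
\begin{proof} The bounds (\ref{tail}) follow from Lemma \ref{reg}, Proposition \ref{var} and scaling. Lemma \ref{reg} also shows that $\Phi$ is locally Lipschitz. Clearly $\Phi$ is non-increasing and $\Phi(0+)=1$.

Suppose that $\Phi(t_1)=\Phi(t_2)$ with $t_1<t_2$. Choose traps of cost at most one, and points in them, for which $F_x(t_2)\to\Phi(t_2)$. By Lemma \ref{reg} and Montel's theorem, a subsequence of these functions converges to a holomorphic function $F$. On $(0,\infty)$, $F$ is non-increasing and at most $\Phi$. It is therefore constant on $[t_1,t_2]$, and so everywhere. This is impossible, since $F(t_2)>0$ and $\Phi(t)\to0$.
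\end{proof}

\section{Stability of exit times}\label{secstab}

We now show that exit times are insensitive to small changes in the Green kernel and the speed measure. This takes the place of the continuity results of \cite{Cro}, Section 3. As only exit times are involved, moments will suffice.

Say that two killed trees $T$, $T'$ are \emph{$\delta$-close} if their state spaces have finite partitions $(S_i)$, $(S_i')$ into cells of positive measure such that
\[\sum_i|\nu(S_i)-\nu'(S_i')|\leq\delta,\qquad|g(x,y)-g'(x',y')|\leq\delta\]
whenever $x$ corresponds to $x'$ and $y$ to $y'$. Here, two points correspond if their cells have the same index.

\begin{lem}\label{stab} Given $M,t,\eps>0$, there exists $\delta>0$ such that any two $M$-bounded, $\delta$-close killed trees satisfy
\[\left|\PP^T_x(\tau>t)-\PP^{T'}_{x'}(\tau>t)\right|\leq\eps,\qquad\left|\lambda(T)^{-1}-\lambda(T')^{-1}\right|\leq\eps,\]
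for all corresponding $x,x'$.
\end{lem}
\begin{proof} Kac's moment formula gives $\EE_x\tau^k=k!\,G^k1(x)\leq k!M^{2k}$. Let $\delta_k$ be the supremum of $|G^k1(x)-(G')^k1(x')|$ over corresponding points. Comparing the outermost integrals cell by cell gives $\delta_k\leq2M^{2k-1}\delta+M^2\delta_{k-1}$, so that $\delta_k\leq2kM^{2k-1}\delta$.

Consider any sequence of pairs of trees, and of corresponding points, with $\delta\to0$. Along a subsequence, both exit times converge in law. The limits have the same moments, and these determine the law. By the derivative bound of Lemma \ref{reg}, this law has no atom at $t$. The first claim follows.

For the second, put $\theta=1/\lambda(T)\leq M^2$. Comparison with the principal eigenfunction, and Cauchy-Schwarz, give
\[\theta^k\leq\sup_xG^k1(x)\leq M^2\theta^{k-1}.\]
So any subsequential limits $\theta,\theta'$ for the two trees satisfy $\theta^k\leq M^2(\theta')^{k-1}$ for all $k$. Thus $\theta\leq\theta'$, and equality holds by symmetry.
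\end{proof}

\section{Thin subsets of the random graph}\label{secthin}

This section describes the sets from which the walk can be slow to escape. For a vertex set $A$, let $\partial A$ be the set of edges leaving $A$, and $\vol(A)$ the sum of the degrees in $A$. Let $L$ be a large parameter, and put
\[\eta:=L^{-1/4},\qquad M_0:=3(1+\kappa)/\alpha,\qquad\gamma:=\alpha/(4c).\]
We will take $L=\log n$, except in the proof of Theorem \ref{lif}, where $L$ is fixed as $n\to\infty$. Call $A$ \emph{thin} if it is connected and $|\partial A|\leq\eta|A|$.

If $A$ is a given set of $s$ vertices, then $|\partial A|$ is binomial with parameters $s(n-s)$ and $c/n$. Markov's inequality applied to $\eta^{|\partial A|}$ gives
\begin{equation}\label{bin}
\PP(|\partial A|\leq\eta s)\leq e^{-cs+\xi_ss},\qquad\xi_s:=\eta\log(1/\eta)+c\eta+cs/n.
\end{equation}
This event is independent of the edges inside $A$.

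\begin{lem}\label{count} For $L$ large and $s\leq\gamma n$, the expected number of thin sets of size $s$ in $G(n,c/n)$ is at most $Cne^{-\alpha s/2}$. The expected number of these that contain a cycle is at most $Cs^2e^{-\alpha s/2}$.
\end{lem}
\begin{proof} Summing over spanning trees, the first expectation is at most
\[\binom{n}{s}s^{s-2}(c/n)^{s-1}e^{-cs+\xi_ss}\leq(n/c)e^{-(\alpha-\xi_s)s},\]
and $\xi_s\leq\alpha/2$. Requiring an additional edge multiplies the bound by at most $s^2c/n$.
\end{proof}

For the rest of the section, $c>1$. With high probability, $|\C|$ is of order $n$ and all degrees are at most $\log n$. There is also an integer $C_1$ such that, with high probability, every vertex set $A$ spans at most $C_1|A|$ edges. Indeed, for large $C_1$, the probability that this fails is at most
\[\sum_s\left(\frac{en}{s}\Big(\frac{ecs}{C_1n}\Big)^{C_1}\right)^s\leq\sum_{s=1}^n\left(\frac{s}{2n}\right)^s\rightarrow0.\]
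We work on these events from now on. Call $A$ a \emph{$\beta$-bottleneck} if it is connected and $|\partial A|<\beta\vol(A)$. Since $\vol(A)\leq2C_1|A|+|\partial A|$,
\begin{equation}\label{beta}
\mbox{every $\beta$-bottleneck is thin, where }\beta:=\eta/(2C_1+1).
\end{equation}

We use two published results on the giant component. The first is due to Luczak and McDiarmid \cite{LM}, and the second to Ding, Lubetzky and Peres \cite{DLP}.

\begin{thm}[\cite{LM}, \cite{DLP}]\label{input} Fix $c>1$.\\
(a) For every $\gamma'>0$ there exists $h>0$ such that, with high probability, every partition of $\C$ into two parts of size at least $\gamma'n$ is crossed by at least $hn$ edges.\\
(b) There is a random multigraph, having of order $n$ vertices with high probability, with the following property. Attach an independent Poisson$(\mu)$ Galton-Watson tree to each of its vertices. Then every graph property that holds with high probability for the result also holds with high probability for $\C$.
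\end{thm}

Let $\mathcal{A}$ be the family of thin subsets of $\C$ with at most $M_0L$ vertices, and let $U$ be their union.

\begin{lem}\label{thin} Let $L=\log n$ and fix $\delta>0$. With high probability:\\
(a) every thin set $A\subseteq\C$ with $\pi(A)\leq1/(1+\delta)$ belongs to $\mathcal{A}$;\\
(b) every $A\in\mathcal{A}$ with $|A|\geq\delta L$ induces a tree;\\
(c) $\pi(U)\leq1/L$.
\end{lem}
\begin{proof} Lemma \ref{count} gives (b), and also excludes thin sets with $M_0L<|A|\leq\gamma n$. Suppose that $A$ is as in (a) and $|A|>\gamma n$. The volume of $\C\backslash A$ is of order $n$, and is at most $2C_1|\C\backslash A|+\eta n$. So $|\C\backslash A|$ is of order $n$ as well. Since $|\partial A|\leq\eta n=o(n)$, this contradicts Theorem \ref{input}(a).

Each $A\in\mathcal{A}$ has a boundary edge, so $|A|\geq1/\eta$. By Lemma \ref{count}, the expected number of vertices in thin sets with sizes in $[1/\eta,M_0L]$ is at most $Cn\exp(-\alpha L^{1/4}/3)$. As degrees are at most $L$, (c) follows from Markov's inequality.
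\end{proof}

\section{Encoding trees by skeletons}\label{secskel}

We now approximate discrete trees by traps, and count the trees that are approximated by a given trap. A \emph{planted tree} is a finite graph tree $T$ with a root $\rho$ of degree one. We write $A$ for its set of non-root vertices, and $|T|:=|A|$. Given a speed measure on $A$, it is a killed tree with unit edge lengths.

A \emph{type} is a trap $\ty$ whose parameters $\ell_e,m_e$ are integers. Subdivide each edge $e$ of $\ty$ into $\ell_e$ unit edges, and suppose that the resulting tree is embedded in $T$, root to root. Let $A_e$ be the set of vertices of $T$ whose nearest embedded vertex lies on $e$, the endpoint of $e$ nearer the root being excluded. These sets partition $A$. If $|A_e|=m_e$ for every $e$, we call the embedding a \emph{skeleton of type $\ty$}. It has \emph{mesh} $r$ if every $\ell_e$ is at most $r$ and every vertex of $T$ is within distance $r$ of it.

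\begin{lem}\label{coarse} Fix $\delta>0$ and let $K:=1+2M_0/\delta$. For $L$ large, every planted tree with $|T|\leq M_0L$ has a skeleton, of type $\ty$ say, with at most $K$ edges and mesh $\lceil\delta L\rceil$. Suppose that $\nu$ is twice counting measure, or that $\nu\geq\deg_T$ and $\nu(A)-\deg_T(A)\leq\eta M_0L$. Then $L^{-1}T$ and $L^{-1}\ty$ are $3M_0$-bounded and $7\delta$-close.
\end{lem}
\begin{proof} Put $r=\lceil\delta L\rceil$ and start from the root edge. While some vertex is at distance $r$ from the current skeleton, add the path leading to it. There are at most $M_0/\delta$ steps. Each adds one edge to the type and subdivides at most one other. This gives the first claim.

As cells, use the sets $A_e$ in $T$ and the edges $e$ in $\ty$. Let $e^+$ be the endpoint of $e$ further from the root. Points of $A_e$ are within $2r$ of $e^+$, and points of $e$ are within $r$ of it. Both Green kernels are 1-Lipschitz in each variable, and they agree on the points $e^+$. So they differ by at most $6r$ at corresponding points.

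The set $A_e$ induces a tree. It has one boundary edge towards the root, and one for each child of $e$. Hence $\sum_e|\deg_T(A_e)-2m_e|\leq2K$. For either choice of $\nu$, it follows that $\sum_e|\nu(A_e)-2m_e|=o(L)$. Boundedness is clear.
\end{proof}

\begin{lem}\label{enum} Let $\ty$ be a type with $K$ edges and total mass $s$. Let $Z(\ty)$ be the number of pairs consisting of a planted tree on a given set of $s$ non-root vertices and a skeleton of type $\ty$ in it. Then
\begin{equation}\label{Z}
(es^2)^{-K}e^{-I(\ty)}\leq(ce^{-c})^s\frac{Z(\ty)}{s!}\leq e^{-I(\ty)}.
\end{equation}
Consequently, the expected number of thin sets in $G(n,c/n)$ that induce a tree which, when planted at some vertex, has a skeleton of type $\ty$, is at most
\begin{equation}\label{first}
Cn\exp\left(-I(\ty)+\xi_ss\right).
\end{equation}
\end{lem}
\begin{proof} First choose the sets $A_e$. Within $A_e$, choose the $\ell_e$ skeleton vertices in order, and then a forest rooted at them. There are $\ell m^{m-\ell-1}$ forests on $m$ vertices with $\ell$ given roots. Therefore
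\[\frac{Z(\ty)}{s!}=\prod_e\frac{\ell_e}{m_e}\frac{m_e^{m_e-\ell_e}}{(m_e-\ell_e)!}.\]
Now (\ref{Z}) follows from $ce^{-c}=e^{-\alpha-1}$ and $(j/e)^j\leq j!\leq e\sqrt{j}(j/e)^j$, $j\geq1$. By (\ref{bin}), the expectation in question is at most $\binom{n}{s}Z(\ty)(c/n)^{s-1}e^{-cs+\xi_ss}$, which gives (\ref{first}).
\end{proof}

In the other direction, every trap can be realised at the price given by its cost. A planted tree is \emph{pendant} in a graph if it is a subgraph and its root edge is the only other edge touching $A$, besides those of $T$ within $A$.

\begin{lem}\label{real} Fix a trap $\T$ and $\delta>0$. For large $L$ there is a type $\ty_L$, of total mass $O(L)$, with the following properties.\\
(a) Let $T$ have a skeleton of type $\ty_L$, and let $\nu$ be $\deg_T$ or twice counting measure. Then $L^{-1}T$ is $\delta$-close to $\T$, and is $M$-bounded for some $M$ depending only on $\T$.\\
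(b) The probability $q_L$ that a Poisson$(\mu)$ Galton-Watson tree is a planted tree with a skeleton of type $\ty_L$ is at least $\exp(-(I(\T)+o(1))L)$.\\
(c) There is a constant $c_0>0$ such that, if $c>1$ and $nq_L\to\infty$, then with high probability $\C$ contains at least $c_0nq_L$ disjoint pendant trees with a skeleton of type $\ty_L$.
\end{lem}
\begin{proof} Subdivide $\T$ so that every $m_e$ is at most $\delta/20$. This changes neither the process nor the cost. Let $K$ be the resulting number of edges, and let $\ty_L$ have parameters $\lceil L\ell_e\rceil$, $\lceil Lm_e\rceil$. Then $I(\ty_L)=(I(\T)+o(1))L$. A skeleton of this type has mesh $\lceil\delta L/20\rceil$, because each $A_e$ has at most that many vertices. Rounding changes distances and masses by $O(K)$. So (a) follows from the estimates in the proof of Lemma \ref{coarse}.

A Poisson$(\mu)$ Galton-Watson tree, labelled uniformly at random, equals a given rooted labelled tree on $s$ vertices with probability $\mu^{s-1}e^{-\mu s}/s!$. A skeleton is determined by the images of the points $e^+$, so a tree has at most $s^K$ skeletons of type $\ty_L$. Requiring the root to have one child, and applying this to the descendants of that child,
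\[q_L\geq\mu e^{-\mu}\cdot\mu^{s-1}e^{-\mu s}\frac{Z(\ty_L)}{s!\,s^K}.\]
Since $\mu e^{-\mu}=ce^{-c}$, (b) follows from (\ref{Z}). Part (c) follows from Theorem \ref{input}(b) and the concentration of the binomial distribution.
\end{proof}

\section{Mixing time scaling limit}\label{secmix}

We can now state and prove the precise version of (\ref{main}). In this section, $L=\log n$, and $\tau_A$ is the first time at which $X$ is outside $A$.

\begin{thm}\label{mix} Fix $c>1$. For every $t>0$ and $\eps\in(0,1)$,
\[d_n(t\log^2n)\rightarrow\Phi(t),\qquad\frac{t_{\rm mix}(\eps)}{\log^2n}\rightarrow\Phi^{-1}(\eps)\]
in probability, where $\Phi$ is defined at (\ref{phi}).
\end{thm}

The upper bound is split into two lemmas. The first reduces mixing to escaping from a single thin set.

\begin{lem}\label{reduce} Fix $\delta\in(0,1)$. With high probability, for every $t\geq0$,
\[d_n\left(t+2L^{7/4}\right)\leq\max_{A\in\mathcal{A}}\max_{x\in A}\PP_x(\tau_A>t)+2\delta,\]
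where an empty maximum is zero.
\end{lem}
\begin{proof} Apply Lemma \ref{escape} to $\C$, with $\beta$ as at (\ref{beta}). For each $x$, we obtain a stopping time $\Gamma$ and a set $A_x$ such that the law of $X_\Gamma$ is at most $(1+\delta)\pi$, and
\[\EE_x(\Gamma-\tau_{A_x})_+\leq CL^{3/2}.\]
By (\ref{beta}) and Lemma \ref{thin}(a), either $A_x$ is empty or $x\in A_x\in\mathcal{A}$.

Put $w=L^{13/8}$. If $y\notin U$, then $A_y$ is empty, so $\PP_y(\Gamma>w)\leq CL^{-1/8}$. Lemma \ref{smooth} then gives
\[\left\|\PP_y(X_{L^{7/4}}\in\cdot)-\pi\right\|_{TV}\leq\delta+CL^{-1/8}.\]
For general $x$, apply the strong Markov property at $\Gamma$ on the event $\{\Gamma\leq t+w,\ X_\Gamma\notin U\}$. The complement of this event has probability at most $\PP_x(\tau_{A_x}>t)+CL^{-1/8}+2\pi(U)$. Since the distance to $\pi$ is non-increasing in time, Lemma \ref{thin}(c) completes the proof.
\end{proof}

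\begin{lem}\label{exit} Fix $t,\eps>0$. With high probability, $\PP_x(\tau_A>tL^2)\leq\Phi(t)+2\eps$ for all $x\in A\in\mathcal{A}$.
\end{lem}
\begin{proof} Let $\delta>0$ be small. If $|A|<\delta L$, then the resistance from $x$ to the complement of $A$ is at most $|A|$. So $\EE_x\tau_A\leq|A|\vol(A)\leq C\delta^2L^2$, and Markov's inequality suffices.

Otherwise $A$ induces a tree, by Lemma \ref{thin}(b). Keep one edge of $\partial A$ as a root edge, to obtain a planted tree $T$. Let $\nu$ be the degree in $\C$. The process on $(T,\nu)$ is $X$ with its jumps along the other edges of $\partial A$ suppressed. Its killing time therefore stochastically dominates $\tau_A$. As $A$ is thin, Lemma \ref{coarse} applies, and gives a type $\ty$ with at most $K$ edges such that $L^{-1}T$ and $L^{-1}\ty$ are $7\delta$-close.

There are only $O(L^{2K})$ types with at most $K$ edges and total mass at most $M_0L$. For these, $\xi_ss=o(L)$. By (\ref{first}), the probability that any such type with $I(\ty)>(1+\delta)L$ occurs is at most $n^{-\delta+o(1)}$. So we may assume that $I(L^{-1}\ty)\leq1+\delta$. By Lemma \ref{stab} and scaling, for small enough $\delta$,
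\[\PP_x(\tau_A>tL^2)\leq\Phi\left(t(1+\delta)^{-2}\right)+\eps.\]
The result follows from the continuity of $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mix}] For any $t'<t$, Lemmas \ref{reduce} and \ref{exit} give $d_n(tL^2)\leq\Phi(t')+o(1)$ in probability. Letting $t'\uparrow t$ gives the upper bound.

For the lower bound, fix $\eps>0$. Choose a trap $\T$ and a point $x\in\T$ with $\PP^\T_x(\tau>t)\geq\Phi(t)-\eps$. Shrinking $\T$ slightly, we can arrange that this holds with $I(\T)<1$. Apply Lemma \ref{real} with $\delta$ small. Then $nq_L\to\infty$. So, with high probability, $\C$ contains a pendant tree $T$ such that $L^{-1}T$, with its degree measure, is $\delta$-close to $\T$. Let $x'$ be a vertex corresponding to $x$. By Lemma \ref{stab},
\[d_n(tL^2)\geq\PP_{x'}(\tau_A>tL^2)-\pi(A)\geq\Phi(t)-2\eps-O(L/n).\]
This proves the first limit. The second follows because $\Phi$ is continuous and strictly decreasing (Proposition \ref{profile}).
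\end{proof}

\section{The bottom of the spectrum}\label{secspec}

We finish with the two results in which the area $\kappa$ appears. On a graph, write
\[\Delta f(y):=\sum_{z\sim y}(f(y)-f(z)),\qquad\En(f):=\sum_{\{y,z\}:\,y\sim z}(f(y)-f(z))^2.\]

\begin{thm}\label{rel} For fixed $c>1$, $t_{\rm rel}/\log^2n\to8/\kappa^2$ in probability. Moreover, $\Phi^{-1}(\eps)\sim8\kappa^{-2}\log(1/\eps)$ as $\eps\downarrow0$.
\end{thm}
\begin{proof} The second claim follows from (\ref{tail}). Let $L=\log n$. Evaluating the semigroup on an eigenfunction gives the standard bound $e^{-t/t_{\rm rel}}\leq2d_n(t)$. So, by Theorem \ref{mix}, for every large fixed $t$,
\[\frac{t_{\rm rel}}{L^2}\leq\frac{t}{\log(1/(2\Phi(t)))}+o(1)\]
in probability. By (\ref{tail}), the first term tends to $8/\kappa^2$ as $t\to\infty$.

Conversely, Proposition \ref{var} and scaling give a trap with $I(\T)<1$ and $\lambda(\T)<\kappa^2/8+\eps$. By Lemmas \ref{real} and \ref{stab}, with high probability $\C$ contains a pendant tree that, with its degree measure, satisfies $L^2\lambda(T)\leq\kappa^2/8+2\eps$. Its principal eigenfunction $\psi$, extended by zero, has ${\rm Var}_\pi(\psi)\geq(1-\pi(A))\pi(\psi^2)$. Hence $1/t_{\rm rel}\leq\lambda(T)/(1-\pi(A))$, which gives the lower bound.
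\end{proof}

Let $N_n(E)$ be $n^{-1}$ times the expected number of eigenvalues of $\Delta$ on $G(n,c/n)$ that lie in $(0,E]$.

\begin{thm}\label{lif} Fix $c\neq1$, and let $N(E)$ be either $\limsup_nN_n(E)$ or $\liminf_nN_n(E)$. As $E\downarrow0$, $\sqrt{E}\log N(E)$ converges to $-\kappa$ if $c<1$, and to $-\kappa/2$ if $c>1$.
\end{thm}
\begin{proof} Put $L=E^{-1/2}$, and let $n\to\infty$ before $L\to\infty$. Events of probability $o(1)$ do not affect $N(E)$. Fix $\eps>0$. Norms $\|\cdot\|$ are taken with respect to counting measure. For a vertex set $A$, let $\Lambda(A)$ be the minimum of $\En(f)/\|f\|^2$ over non-zero $f$ supported in $A$. For a planted tree, let $\Lambda(T)$ be this quantity computed in $T$. It equals $2\lambda(T)$ when $\nu$ is twice counting measure.

We begin with the lower bounds. By Proposition \ref{var}, there is a trap with $\lambda(\T)<1/2$ and $I(\T)<\kappa/2+\eps$. By Lemmas \ref{real} and \ref{stab}, there is then a type $\ty_L$ such that $q_L\geq e^{-(\kappa/2+2\eps)L}$, and such that every tree with a skeleton of this type has $\Lambda(T)\leq E$.

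If $c>1$, then with high probability $\C$ contains $c_0nq_L$ disjoint pendant trees of this kind. Their principal eigenfunctions have disjoint, non-adjacent supports. By the min-max principle, $\Delta$ has at least $c_0nq_L-1$ eigenvalues in $(0,E]$. If $c<1$, then $\mu=c$, and the component of a given vertex converges in law to a Poisson$(\mu)$ Galton-Watson tree. With limiting probability at least $q_L^2/2$, it consists of two such planted trees joined at their roots. This component has $O(L)$ vertices and, by the same principle, an eigenvalue in $(0,E]$. So $N(E)\geq q_L^2/O(L)$.

For the upper bounds, we combine Lemmas \ref{coarse} and \ref{stab} with Proposition \ref{var}. They provide $\delta>0$ and $K$ such that, for large $L$,
\begin{equation}\label{deep}
\begin{array}{l}
\mbox{if $|T|\leq M_0L$ and $\Lambda(T)\leq(1+\delta)E$, then $T$ has a skeleton}\\
\mbox{with at most $K$ edges and cost at least $(\kappa/2-\eps)L$.}
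\end{array}
\end{equation}
By Lemma \ref{count} and the choice of $M_0$, the expected number of vertices in thin sets of size at most $\gamma n$ that contain a cycle, or have more than $M_0L$ vertices, is at most
\begin{equation}\label{junk}
Cne^{-\kappa L}+C.
\end{equation}

Consider first the components other than the giant. With high probability they all have size at most $\gamma n$, and they are thin. By (\ref{junk}), we need only consider trees with at most $M_0L$ vertices. Suppose that such a tree has an eigenfunction $f$ with eigenvalue in $(0,E]$. Let $B_+$ and $B_-$ be components of $\{f>0\}$ and $\{f<0\}$. On $B_+$ we have $\Delta(f\mathbf{1}_{B_+})\leq\Delta f\leq Ef$, so $\Lambda(B_+)\leq E$. Likewise $\Lambda(B_-)\leq E$. Some edge separates $B_+$ from $B_-$. Taking it as the root edge of each side gives two planted trees to which (\ref{deep}) applies. For types $\ty_1,\ty_2$ with masses $s_1,s_2$, and $s=s_1+s_2$, the expected number of such components is at most
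\[\frac{n^{s}Z(\ty_1)Z(\ty_2)}{s_1!\,s_2!}\left(\frac cn\right)^{s-1}e^{-cs+cs^2/n}\leq Cne^{-I(\ty_1)-I(\ty_2)+cs^2/n}.\]
There are polynomially many types in $L$. So these components contribute at most $e^{-(\kappa-3\eps)L}$ to $N(E)$. This completes the case $c<1$.

Now let $c>1$, and consider $\C$. Call a thin set $A\subsetneq\C$ with $|A|\leq\gamma n$ \emph{deep} if it contains a cycle, or $|A|>M_0L$, or $\Lambda(A)\leq(1+\delta)E$. Let $D$ be the union of the deep sets. Discarding all but one boundary edge can only decrease $\Lambda(A)$. So (\ref{first}), (\ref{deep}) and (\ref{junk}) give
\begin{equation}\label{D}
\EE|D|\leq ne^{-(\kappa/2-2\eps)L}+C.
\end{equation}
Let $f$ be a function on $\C$ that has sum zero and vanishes on $D$, and let $a$ be a median of $f$. Apply Lemma \ref{split} to $(f-a)_+$ and $(f-a)_-$, with $\beta$ as at (\ref{beta}). The bottlenecks produced are thin and have at most $|\C|/2$ vertices. By Theorem \ref{input}(a), for large $L$ they have at most $\gamma n$ vertices. On a deep one, the corresponding function $h_i$ is at most $|a|$. On any other, $\|h_i\|^2\leq\En(h_i)/((1+\delta)E)$. Hence
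\[\|f\|\leq\|f-a\|\leq\left(\frac{\sqrt2}{\beta}+\frac{L}{\sqrt{1+\delta}}\right)\En(f)^{1/2}+|a||D|^{1/2}.\]
Here $\beta^{-1}=O(L^{1/4})$ and $a^2\leq2\|f\|^2/|\C|$. So there is a $\delta_1>0$, depending only on $\delta$, such that for large $L$ the condition $|D|\leq\delta_1|\C|$ implies $\En(f)>E\|f\|^2$ for all such $f\not\equiv0$. In that case, by the min-max principle, $\C$ has at most $|D|$ eigenvalues in $(0,E]$. In the other case it has at most $|\C|\leq|D|/\delta_1$. The result now follows from (\ref{D}).
\end{proof}

\appendix
\section{Appendix}

In the three lemmas below, $X$ is the unit-rate simple random walk on a finite connected graph with vertex set $W$, $|W|\geq2$. Its stationary law is $\pi$, its semigroup is $(P_t)$, and $\beta,\delta\in(0,1)$. Stopping times may use additional randomness.

\subsection{Escape from bottlenecks}

The next lemma is applied in Lemma \ref{reduce}. The stopping rule is a version of the local rule of \cite{LW}, and the use of connected level sets follows \cite{FRb}. What we add is that all the delay can be charged to the first exit from one set.

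\begin{lem}\label{escape} For each $x\in W$ there exist a stopping time $\Gamma$ and a set $A$ with the following properties. The law of $X_\Gamma$ under $\PP_x$ is at most $(1+\delta)\pi$. The set $A$ is either empty, or is a $\beta$-bottleneck containing $x$ with $\pi(A)\leq1/(1+\delta)$. Finally,
\[\EE_x(\Gamma-\tau_A)_+\leq15\beta^{-2}\log\vol(W).\]
\end{lem}
\begin{proof} Let $u$ minimise $\frac12\En(u)-u(x)+(1+\delta)\pi(u)$ over $u\geq0$. A minimiser exists because $u(x)-\pi(u)$ is bounded by a multiple of $\En(u)^{1/2}$. Put $\sigma:=\mathbf{1}_{\{x\}}-\Delta u$ and $D_s:=\{u>s\}$. The optimality conditions say that $\sigma\leq(1+\delta)\pi$, with equality on $D_0$. Off $D_0$ we have $\Delta u\leq0$. So $\sigma$ is a probability measure and $\pi(D_0)\leq1/(1+\delta)$. Also $x\in D_0$, since otherwise $\sigma(x)\geq1$, whereas $\pi(x)\leq1/2$.

Define $\Gamma$ by stopping at rate $\sigma(y)/(u(y)\deg(y))$ while at $y\in D_0$, and immediately on leaving $D_0$. The function $u$ vanishes off $D_0$ and solves $(\Delta+\sigma/u)u=\mathbf{1}_{\{x\}}$ on $D_0$. It is therefore the Green function of the stopped walk: the expected time spent at $y$ before $\Gamma$ is $u(y)\deg(y)$. It follows that $X_\Gamma$ has law $\sigma$.

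Let $s\geq0$, and let $B$ be a component of $D_s$. Summing $\Delta u$ over $B$ gives
\begin{equation}\label{flux}
0<\sum_{y\in B,\ z\notin B,\ y\sim z}(u(y)-u(z))=\mathbf{1}_{\{x\in B\}}-\sigma(B)\leq1.
\end{equation}
Thus $x\in B$, and so each non-empty $D_s$ is connected. Let $s_*$ be the least $s\geq0$ for which $D_s$ is empty or a $\beta$-bottleneck, and set $A:=D_{s_*}$.

Let $u_2(y)\deg(y)$ be the expected time spent at $y$ after $\tau_A$ and before $\Gamma$. Off $A$, we have $u_2=u\leq s_*$. On $A$, the function $u_2$ is the difference of two Green functions with the same pole, so $(\Delta+\sigma/u)u_2=0$ there. By the maximum principle, $u_2\leq s_*$ everywhere. Since also $u_2\leq u$,
\begin{equation}\label{area}
\EE_x(\Gamma-\tau_A)_+\leq\sum_y\min\{u(y),s_*\}\deg(y)=\int_0^{s_*}\vol(D_s)\,ds.
\end{equation}

Suppose that $s<s_*$ and $\vol(D_s)\geq v$. Then $|\partial D_s|\geq\beta v$. By (\ref{flux}), $u$ drops by at most $2/(\beta v)$ along at least half of the edges in $\partial D_s$. The outer endpoints of these edges have total degree at least $\beta v/2$. So $\vol(D_{s'})\geq(1+\beta/2)v$ whenever $0\leq s'\leq s-2/(\beta v)$. Consequently, the set of $s<s_*$ with $v\leq\vol(D_s)<(1+\beta/2)v$ has length at most $2/(\beta v)$, and contributes at most $3/\beta$ to (\ref{area}). At most $5\beta^{-1}\log\vol(W)$ such ranges cover all possible volumes.
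\end{proof}

\subsection{From stopping times to fixed times}

The following is a simple single-vertex form of the comparison between stopping rules and mixing in \cite{PS}.

\begin{lem}\label{smooth} Suppose that the law of $X_\Gamma$ under $\PP_y$ is at most $(1+\delta)\pi$. Then, for $t\geq2w>0$,
\[\left\|\PP_y(X_t\in\cdot)-\pi\right\|_{TV}\leq\delta+\PP_y(\Gamma>w)+4w/t.\]
\end{lem}
\begin{proof} Let $0\leq f\leq1$, and put $H:=\int_{t-w}^t|\partial_sP_sf|\,ds$. The spectral theorem gives $\|\partial_sP_sf\|_{L^2(\pi)}\leq1/s$, so $\pi(H)\leq2w/t$. On $\{\Gamma\leq w\}$, we have $|P_{t-\Gamma}f-P_tf|\leq H$. By the strong Markov property,
\[\left|P_tf(y)-\EE_y(P_tf(X_\Gamma))\right|\leq\PP_y(\Gamma>w)+\EE_y(H(X_\Gamma))\leq\PP_y(\Gamma>w)+4w/t.\]
The law of $X_\Gamma$ is within $\delta$ of $\pi$ in total variation, and $\pi(P_tf)=\pi(f)$. The result follows.
\end{proof}

\subsection{Splitting a function along its level sets}

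The last lemma is used in Theorem \ref{lif}. It is a functional version of the separation of a graph into an expanding part and islands, as in \cite{Vir} and \cite{BKW}.

\begin{lem}\label{split} Every $f:W\to[0,\infty)$ can be written as $f=b+\sum_ih_i$, where $0\leq h_i\leq f$, the $h_i$ are supported on disjoint $\beta$-bottlenecks $A_i\subseteq\{f>0\}$, and
\[\sum_i\En(h_i)\leq\En(f),\qquad\sum_yb(y)^2\deg(y)\leq2\beta^{-2}\En(f).\]
\end{lem}
\begin{proof} Among the components of the sets $\{f>s\}$, $s\geq0$, consider those that are $\beta$-bottlenecks, and let $(A_i)$ be the maximal ones. Any two components that meet or are adjacent are nested, so the $A_i$ are disjoint and non-adjacent. Let $s_i$ be the least $s\geq0$ for which $A_i$ is a component of $\{f>s\}$. Put $h_i:=(f-s_i)\mathbf{1}_{A_i}$ and $b:=f-\sum_ih_i$. Each edge touches at most one $A_i$, and along it both $h_i$ and $b$ change by no more than $f$ does. Hence $\sum_i\En(h_i)\leq\En(f)$ and $\En(b)\leq\En(f)$.

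For $s\geq0$, the set $\{b>s\}$ is the union of those components of $\{f>s\}$ that are not contained in any $A_i$. By maximality, none of these is a $\beta$-bottleneck. So $|\partial\{b>s\}|\geq\beta\vol(\{b>s\})$. The co-area formula and Cauchy-Schwarz now give
\[\beta\sum_yb(y)^2\deg(y)\leq\sum_{\{y,z\}:\,y\sim z}|b(y)^2-b(z)^2|\leq\left(2\En(b)\sum_yb(y)^2\deg(y)\right)^{1/2},\]
which completes the proof.
\end{proof}

\end{document}
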